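\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\An}{\mathbb A}
\newcommand{\g}{\mathfrak g}
\newcommand{\slth}{\widehat{\mathfrak{sl}}_2}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\Rc}{\check R}
\newcommand{\Ct}{\widetilde C}
\newcommand{\Pt}{\widetilde\Phi}
\newcommand{\Vb}{\overline V}
\newcommand{\Vh}{\widehat V}
\newcommand{\sD}{\mathsf D}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ve}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\title{Ground states and spectrum of infinite XXZ chains}
\author{Claude}
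\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the infinite antiferromagnetic XXZ chain whose sites carry a fundamental module of a simply-laced quantum affine algebra, for $0<q<1$. We prove that the traces of level one vertex operators define pure ground states, and that the Hilbert space of each of them is the completion of $V(\la)\otimes V(\la)^*$. On this space we construct commuting transfer matrices. They are holomorphic in an explicit annulus and satisfy relations of the form $T_iT_i=\prod_jT_j$. We deduce that every joint eigenvalue is that of finitely many particles with explicit dispersion laws. In particular, the Hamiltonian has a spectral gap for every $q$, bounded below by the value which the Bethe ansatz predicts. No hypothesis on Bethe roots is used.
\end{abstract}
\maketitle

\section{Introduction}

A quantum affine algebra $U_q\g$ and a finite-dimensional module $V$ give rise to an integrable spin chain, the XXZ model.

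On a chain of finite length its spectrum is governed by the Bethe ansatz. Frenkel and Hernandez \cite{FH} expressed the eigenvalues of the transfer matrices through polynomials $Q_i$. Feigin, Jimbo, Miwa and Mukhin \cite{FJMM} proved the Bethe ansatz equations for the zeroes of these polynomials.

The questions of statistical mechanics concern the infinite chain. One wants to know the ground states, their correlation functions, and the spectrum above them. In the antiferromagnetic case the number of Bethe roots grows with the length, and the answers are usually extracted from a hypothesis on how the roots are distributed.

Davies, Foda, Jimbo, Miwa and Nakayashiki \cite{DFJMN} proposed to work with the infinite chain from the start, see also \cite{JMMN}, \cite{JM}, and \cite{DO}, \cite{Ko} for higher rank. For real $q$ with $|q|<1$ their approach makes three predictions.
\begin{enumerate}
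\item[(a)] Each level one module $V(\la)$ labels a ground state, whose correlation functions are traces of vertex operators over $V(\la)$.
\item[(b)] The space of states above it is a completion of $V(\la)\otimes V(\la)^*$.
\item[(c)] This space is made up of states with finitely many massive particles.
\end{enumerate}
These predictions were based on the limit $q\to0$, on expansions in $q$, and on Baxter's corner transfer matrix argument \cite{Ba}.
\medskip

In this paper we prove (a) and (b), and we prove (c) in the sense that the spectrum contains nothing but multi-particle eigenvalues. We do this for every simply-laced $\g$, every fundamental module $V$, and every $0<q<1$.

The main point is that vertex operators are unitary maps between Hilbert spaces, and that they converge in an explicit disc larger than the one needed to define the model. The transfer matrices of the infinite chain are then commuting normal operators. By the spectral theorem their joint eigenvalues are holomorphic functions in a known annulus. This analyticity plays the role which the polynomiality of $Q_i$ plays in \cite{FJMM}.
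\medskip

The basic example is $\g=\slth$ and $V=\C^2$. Up to normalization, the Hamiltonian is
\begin{align}\label{XXZ}
H_{XXZ}=\sum_{n\in\Z}\bigl(\sigma^x_n\sigma^x_{n+1}+\sigma^y_n\sigma^y_{n+1}+\Delta\sigma^z_n\sigma^z_{n+1}\bigr),
\qquad \Delta=\frac{q+q^{-1}}2>1.
\end{align}
We show that an eigenvalue $\tau(z)$ of the transfer matrix is holomorphic for $q<|z|<q^{-3}$, has modulus one on the unit circle, and satisfies
\begin{align*}
\tau(qz)\,\tau(q^{-1}z)=1.
\end{align*}
Such a function is determined, up to sign, by its finitely many zeroes on the circle $|z|=q^{-1}$. These zeroes are the spinons. Each of them contributes a positive amount of energy, so the state we started from is a ground state and there is a gap.

For general $\g$ we have a transfer matrix $T_i(z)$ for each node $i$ of the finite Dynkin diagram, and
\begin{align*}
T_i(qz)\,T_i(q^{-1}z)=\prod_{j\sim i}T_j(z).
\end{align*}
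We solve these relations in Theorem \ref{thm:spec}. A joint eigenvalue is described by a finite set of particles $(j_a,\xi_a)$, where $j_a$ is a node and $|\xi_a|=1$. If the sites carry the $i$-th fundamental module, the energy is
\begin{align}\label{eps}
\sum_a\ve_{i,j_a}(\xi_a),\qquad \ve_{i,j}(\xi)=\sum_{r\in\Z}\Ct_{i,j}(q^{|r|})\,\xi^r>0,
\end{align}
where $\Ct$ is the inverse quantum Cartan matrix. Our main result, Theorem \ref{thm:main}, combines this formula with (a), (b) and the exponential decay of correlations.
\medskip

Much is known for \eqref{XXZ}. The ground state energy was obtained in \cite{YY}, and the gap was predicted in \cite{dCG}. The correlation functions of \cite{JMMN} were rederived from the Bethe ansatz in \cite{KMT}, and the condensation of Bethe roots was proved in \cite{Kz}. N\'eel order and the existence of a gap for all $\Delta>1$ were established in \cite{ADW} by probabilistic methods. In higher rank there are Bethe ansatz computations going back to \cite{BVV}, and for small $q$ one can turn to perturbation theory \cite{DFF}. We know of no earlier proof of (a), (b) or the gap in higher rank outside the perturbative range. The exclusion of all other spectrum appears to be new even for \eqref{XXZ}.

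We borrow several ideas. The grading acts as a lattice Lorentz boost, as in \cite{Ba}, \cite{Th}. Excitations were computed from a functional relation, with analyticity as an assumption, in \cite{KZ}. Our states are finitely correlated states \cite{FNW} with an infinite-dimensional auxiliary space, and the crossing symmetry is an instance of the duality in \cite{BJKW}. The link between half-line algebras and inner functions is in the spirit of \cite{LW}, and the map in \eqref{mix} is the modular nuclearity map of \cite{BDL}.

We also say what is not proved. We do not show that every admissible set of particles occurs, and we do not compute multiplicities. Thus our value of the gap is a lower bound. We do not show that there are no other ground states.
\medskip

The text is organized as follows. Section \ref{sec:pre} collects known facts and defines the chain. In Section \ref{sec:vo} we prove that vertex operators are unitary. Transfer matrices and their functional relations are the subject of Section \ref{sec:T}. In Section \ref{sec:bethe} we find the form of the joint eigenvalues, and in Section \ref{sec:gs} we apply it to the spin chain. The Appendix contains the convergence estimate.

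\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
Let $\g$ be an untwisted affine Lie algebra of type $ADE$, with nodes $\widehat I=\{0\}\sqcup I$, simple roots $\al_i$ and null root $\delta$. We take $(\al_i,\al_i)=2$ and $(\rho,\al_i)=1$. Weights modulo $\delta$ are called classical. Let $C$, $P$, $Q$, $\varpi_j$, $h$ be the Cartan matrix, the weight lattice, the root lattice, the fundamental weights and the Coxeter number of the finite type diagram $I$. We write $i\sim j$ for adjacent nodes of $I$. Throughout, $0<q<1$.

The adjacency matrix $\mathsf A=2-C$ has norm less than $2$. For $0<x\le1$ set
\begin{align*}
\Ct(x)=(x+x^{-1}-\mathsf A)^{-1}=\sum_{n\ge0}\mathsf A^n(x+x^{-1})^{-n-1}.
\end{align*}
Then $\Ct(x)=O(x)$ as $x\to0$, and $\Ct(1)=C^{-1}$ has positive entries.

The function $s(\xi)=\sum_{r\in\Z}\xi^r/(q^r+q^{-r})$ is positive on the unit circle, by Poisson summation for $1/\cosh$. The function $\ve_{i,j}$ in \eqref{eps} is the sum of the convolution powers $s^{*(n+1)}$ with coefficients $(\mathsf A^n)_{i,j}\geq 0$, not all zero. Hence
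\begin{align}\label{mass}
m_{i,j}=\min_{|\xi|=1}\ve_{i,j}(\xi)>0.
\end{align}

\subsection{Quantum affine algebra}
Let $U=U_q\g$ be the algebra with Chevalley generators $e_i,f_i,k_i^{\pm1}$ ($i\in\widehat I$). Our conventions are those of \cite{FJMM}, except that the level is not set to zero. In particular,
\begin{gather*}
\Delta e_i=e_i\otimes1+k_i\otimes e_i,\quad \Delta f_i=f_i\otimes k_i^{-1}+1\otimes f_i,\quad \Delta k_i=k_i\otimes k_i,\\
S(e_i)=-k_i^{-1}e_i,\qquad S(f_i)=-f_ik_i.
\end{gather*}
We denote by $U^+$, $U^-$ the subalgebras generated by the $e_i$, respectively the $f_i$, and set $U_i=\langle e_i,f_i,k_i^{\pm1}\rangle$. The universal $R$ matrix is $\cR=\Theta\,q^{-t_\infty}$. Here $q^{-t_\infty}$ acts on a tensor product of vectors of weights $\nu,\nu'$ by $q^{-(\nu,\nu')}$, and
\begin{align}\label{Theta}
\Theta=\sum_{\beta}\sum_sE_{\beta,s}\otimes F_{\beta,s},\qquad E_{\beta,s}\in U^+_\beta,\quad F_{\beta,s}\in U^-_{-\beta}.
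\end{align}

Define an antilinear anti-involution by $k_i^*=k_i$, $e_i^*=k_if_i$. It commutes with $\Delta$. A module is {\it unitary} if it has an inner product with $\langle yx,x'\rangle=\langle x,y^*x'\rangle$ for $y\in U$. Inner products are antilinear in the first argument, and $\dagger$ denotes the adjoint of an operator.

Finite-dimensional modules $W$ are assumed to be of type $1$. We write $W(z)$ for the twist of $W$ by $e_0\mapsto ze_0$, $f_0\mapsto z^{-1}f_0$. Let $W^*$ and $W^\vee$ be the duals defined by $S$ and by $S^{-1}$. Let $W^\sharp$ be the twist of $W^*$ by the automorphism
\begin{align*}
\theta:\quad e_i\mapsto qe_i,\quad f_i\mapsto q^{-1}f_i,\quad k_i\mapsto k_i\qquad(i\in\widehat I).
\end{align*}
We have $W(z)^\sharp=W^\sharp(z)$ and $(W_1\otimes W_2)^\sharp=W_2^\sharp\otimes W_1^\sharp$.

If $W$ is unitary, then so is $W^\sharp$ with the dual inner product. Indeed, $e_i$ acts on $W^\sharp$ as the transpose of $-qk_i^{-1}e_i$. The adjoint of this operator is the transpose of $-q^{-1}f_i$, which is how $k_if_i$ acts.

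\subsection{Level one modules}
Let $\Lambda$ be the set of dominant classical weights of level one. It contains one element in each class modulo $Q$. For $\la\in\Lambda$ and $j\in I$, let $t_j\la\in\Lambda$ be the element congruent to $\la-\varpi_j$.

The simple module $V(\la)$ with highest weight vector $u_\la$ is integrable and unitary. It has two gradings $D$ and $\sD$, in which $u_\la$ has degree $0$. The homogeneous degree $D$ counts the $f_0$'s, and the principal degree $\sD$ counts all $f_i$'s. The operator $\sD-hD$ depends only on the classical weight, and is an affine function of it. We have
\begin{align*}
V(\la)\subset\Vb(\la)\subset\Vh(\la),
\end{align*}
where $\Vb(\la)$ is the Hilbert completion and $\Vh(\la)$ is the product of the $D$-graded pieces. We use three known facts.
\begin{enumerate}
\item[(L1)] Up to a central factor, the Drinfeld generators $h_{i,r}$ with $r>0$ lie in $U^+_{r\delta}$ \cite{Be}. Each classical weight space of $V(\la)$ is a Fock module over the Heisenberg algebra of all $h_{i,r}$. Its vectors killed by the $h_{i,r}$ with $r>0$ form a line, which is spanned by an extremal vector \cite{FJ}.
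\item[(L2)] For $i\in I$, the Drinfeld generators of node $i$ generate a copy of $U_q\slth$ with raising generators $E_1=e_i$ and $E_0\in U^+_{\delta-\al_i}$ \cite{Be}. It acts integrably, with level one, on $V(\la)$.
\item[(L3)] If $u$ runs over extremal vectors of infinitely many different weights, then the Demazure modules $U^+u$ exhaust $V(\la)$.
\end{enumerate}
For (L3), recall that Demazure modules increase along the Bruhat order and exhaust $V(\la)$. Proper parabolic subgroups of the affine Weyl group are finite, so a sufficiently long reduced word contains any given word as a subword.

\subsection{Fundamental modules}
Fix $a\in\C^\times$. Let $V_j=L(Y_{j,a})$ be the fundamental modules, and let $K_i=L(Y_{i,aq}Y_{i,aq^{-1}})$ be the Kirillov--Reshetikhin modules of length two.
\begin{enumerate}
\item[(F1)] A tensor product of modules $V_{j_b}(z_b)$ is simple if no ratio $z_b/z_c$ lies in $q^{\Z\setminus\{0\}}$. The intertwiner $\Rc_{i,j}(z):V_i(z)\otimes V_j\to V_j\otimes V_i(z)$, normalized on highest weight vectors, is rational in $z$ with poles in $\{q^{-1},q^{-2},\dots\}$. We have $\Rc_{i,i}(1)=1$. See \cite{C}, \cite{Ka}, \cite{FM}.
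\item[(F2)] There is an exact sequence \cite{N1}
\begin{align*}
0\to\bigotimes_{j\sim i}V_j(z)\to V_i(qz)\otimes V_i(q^{-1}z)\to K_i(z)\to0.
\end{align*}
\item[(F3)] On $V_j(z)\otimes V_j$, the element $\cR$ acts by a power series in $z$ which converges for $|z|<1$.
\item[(F4)] For each $\mu\in\Lambda$, there is a weight vector $0\ne v\in V_j$ with $e_i^{(\mu,\al_i)+1}v=0$ for all $i\in\widehat I$.
\end{enumerate}
Fact (F3) follows from (F1). By \cite[Section 7.1]{FJMM}, the series differs from the normalized $R$ matrix by the factor
\begin{align*}
q^{-(\varpi_j,\varpi_j)}\exp\Bigl(\sum_{r>0}(q^{-r}-q^r)\,\Ct_{j,j}(q^r)\frac{z^r}r\Bigr),
\end{align*}
and the numbers $(q^{-r}-q^r)\Ct_{j,j}(q^r)$ are bounded.

For (F4), let $B_j$ be the crystal of $V_j$. By \cite{Nao}, $B(\Lambda_0)\otimes B_j$ is a union of highest weight crystals. So some $b\in B_j$ has $\ve_i(b)\le\delta_{i,0}$ for all $i$, and its upper global basis vector \cite{Ka} settles the case $\mu=\Lambda_0$. The other cases follow by applying the diagram automorphisms in $P/Q$. These change $V_j$ only by a twist $V_j(z)$, because they preserve its set of weights.

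\begin{lem}\label{lem:unitary}
One can choose $a$ so that all $V_j$ are unitary. Then $V_j(z)$ is unitary if and only if $|z|=1$.
\end{lem}
\begin{proof}
Over $\mathbb Q(q)$, the fundamental module has a contravariant symmetric form for which the global basis is almost orthonormal \cite{Ka}, \cite{N2}. This form is positive for small $q$. The dimension of $V_j$ does not depend on $q$ \cite{FM}, so every specialization to $0<q<1$ is simple. Hence the form never degenerates, and it stays positive. After rescaling it on weight spaces and twisting, we get a unitary structure on some $V_j(z_j)$.

Let $W^\dagger$ be the conjugate dual of $W$, with $y$ acting as the adjoint of $y^*$. This functor is exact, preserves tensor products and fixes unitary modules. We have $V_j(z)^\dagger\simeq V_j(b_j/\bar z)$ for some $b_j$. Applying the functor to (F2) gives $b_i=b_j$ for $i\sim j$. Therefore $V_j(z)$ can be unitary only if $|z|^2=b_j$, and this number is independent of $j$. A twist by $z$ with $|z|=1$ preserves unitarity, and the lemma follows.
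\end{proof}

We fix such an $a$. For $|z|=1$ the map $\Rc_{i,j}(z)$ is an isomorphism of simple unitary modules. We take highest weight vectors of norm one, so that it is unitary.

\subsection{The spin chain}\label{sec:chain}
Fix $i\in I$ and put a copy of $V_i$ at each site $n\in\Z$. Let $\mathfrak A$ be the $C^*$-completion of the algebra $\bigotimes_{n\in\Z}\End V_i$ of local observables. The interaction is the Hermitian operator
\begin{align}\label{H}
H_{n,n+1}=-\Rc_{i,i}'(1)\quad\text{acting on the sites $n$, $n+1$}.
\end{align}
For local $b$ set $\partial(b)=\sum_n[H_{n,n+1},b]$. The time evolution $e^{\sqrt{-1}\,t\partial}$ is a group of automorphisms of $\mathfrak A$, and local observables are analytic for it.

A state $\omega$ is a {\it ground state} if $\omega(b^*\partial(b))\ge0$ for all local $b$. In the GNS representation $\pi$ of a ground state, with cyclic vector $\Omega$, the time evolution is generated by a self-adjoint operator $H\ge0$ such that $H\pi(b)\Omega=\pi(\partial b)\Omega$. We call it the Hamiltonian. See \cite[Sections 5.3.3, 6.2]{BR}.

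\medskip
{\it Example.} For $\slth$, the operator $\Rc(z)$ has eigenvalue $1$ on the triplet and $(z-q^2)/(1-q^2z)$ on the singlet. Up to a constant and a telescoping sum, $\sum_nH_{n,n+1}=H_{XXZ}/(2q^{-1}-2q)$.

\section{Vertex operators}\label{sec:vo}

A {\it vertex operator} for a finite-dimensional module $W$ is a module map
\begin{align*}
\Phi:V(\la)\to\Vh(\mu)\otimes W,\qquad\la,\mu\in\Lambda.
\end{align*}
Given a basis $\{v_a\}$ of $W$, we write $\Phi x=\sum_a\Phi_ax\otimes v_a$. The map $\Phi(z)=(z^D\otimes1)\Phi z^{-D}$ is a vertex operator for $W(z)$.

By \cite{FR}, \cite{DJO}, vertex operators correspond bijectively to vectors $v\in W$ of weight $\la-\mu$ with $e_i^{(\mu,\al_i)+1}v=0$ for all $i\in\widehat I$. The last condition forces $\mu+\operatorname{wt}v$ to be dominant. So by (F4) there is a non-zero vertex operator for $V_j$ whenever $\mu=t_j\la$.

\subsection{Uniqueness}
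Let $\Psi:V(\la)\otimes W\to\Vh(\mu)$ be a module map. It is determined by $\psi(w)=\Psi(u_\la\otimes w)$, $w\in W$, and
\begin{align}\label{psi}
y\,\psi(w)=q^{(\la,\beta)}\psi(yw)\qquad(y\in U^+_\beta).
\end{align}

\begin{lem}\label{lem:unique}
Let $W$ be simple with highest weight vector $v$. If $\Psi\ne0$, then $\psi(v)\ne0$, and the homogeneous component of $\psi(v)$ of lowest degree is an extremal vector. The space of all such $\Psi$ has dimension at most one.
\end{lem}
\begin{proof}
The module $W$ stays simple over the Borel subalgebra \cite[Lemma 3.4]{FJMM}, so $W=U^+v$. By \eqref{psi}, $\psi(v)\ne0$. The elements $h_{i,r}$, $r>0$, act on $v$ by scalars, hence also on $\psi(v)$. They lower the degree, so they kill the lowest component of $\psi(v)$. By (L1) this component lies on a line which does not depend on $\Psi$. The projection of $\psi(v)$ to this line is an injective linear function of $\Psi$.
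\end{proof}

Moving a tensor factor to the other side, we obtain the following.

\begin{cor}\label{cor:unique}
If $W_1\otimes W_2^\vee$ is simple, then module maps $V(\la)\otimes W_1\to\Vh(\mu)\otimes W_2$ are unique up to a scalar. In particular, so are vertex operators for a simple module. \qed
\end{cor}

\begin{lem}\label{lem:KR}
Every vertex operator for $K_i(z)$ is zero.
\end{lem}
\begin{proof}
The dual of $K_i(z)$ is a module of the same kind. So it suffices to exclude a non-zero $\Psi$ with $W=K_i(z)$.

Under the subalgebra in (L2), the highest weight vector generates the three-dimensional simple module, with basis $v_k=E_0^kv$, $k=0,1,2$. Let $y_{k,d}$ be the component of $\psi(v_k)$ of degree $d$. By \eqref{psi}, up to non-zero factors,
\begin{align*}
E_1y_{k,d}=y_{k-1,d},\qquad E_0y_{k,d}=y_{k+1,d-1},
\end{align*}
where $y_{-1,d}=y_{3,d}=0$. Choose $y=y_{k,d}\ne0$ with $2d+k$ minimal. It is killed by $E_0$ and $E_1$. So its weights for the two nodes of $\slth$ are non-negative, and their sum is $1$. The weight for $E_1$ is $(\la,\al_i)+2-2k$, whence $k=1$.

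Thus $y$ lies in the image of $E_0$ and in the image of $E_1$. But for one of the two nodes $y$ is a singular vector of weight $0$. In an integrable $U_q\mathfrak{sl}_2$ module, such a vector is not in the image of the raising operator.
\end{proof}

\subsection{Bounded intertwiners}
The algebra $U$ acts by unbounded operators, so composing maps between completions needs some care.

Give $W$ any inner product. Set $M=V(\mu)\otimes W$, $\overline M=\Vb(\mu)\otimes W$, $\widehat M=\Vh(\mu)\otimes W$. Let $M^{int}$ be the set of $x\in\overline M$ which generate a finite-dimensional $U_i$ submodule of $\widehat M$ for each $i\in\widehat I$. If $M'$ is another such module, a {\it bounded intertwiner} is a bounded operator $B:\overline M\to\overline{M'}$ whose restriction $M\to\widehat{M'}$ is a module map.

\begin{lem}\label{lem:bounded}
The space $M^{int}$ is a submodule of $\widehat M$, and it is unitary if $W$ is. A bounded intertwiner restricts to a module map $M^{int}\to M'^{\,int}$.
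\end{lem}
\begin{proof}
Fix $i$. All inner products on $W$ give the same $\overline M$, so we may use one for which $U_i$ acts unitarily. Then $M$ is an orthogonal sum of $U_i$-isotypic components, and $U_i$ acts on each of them by bounded operators. The extension of this action to the closure agrees with the action on $\widehat M$, since convergence in norm implies convergence in each degree.

A vector $x\in M^{int}$ is killed by a polynomial in the Casimir element of $U_i$. So it is orthogonal to all but finitely many isotypic components. Hence there are $x_n\in M$ such that $yx_n\to yx$ in norm for all $y\in U_i$. This shows that $U_ix\subset\overline M$. Passing to the limit also gives the invariance of the inner product and the identity $Byx=yBx$ for $y\in U_i$. Finally, the vectors of $\widehat M$ which are finite under every $U_i$ form a submodule, by the Serre relations.
\end{proof}

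In particular, a composition of bounded intertwiners is a bounded intertwiner. If the modules are unitary, the adjoint of a bounded intertwiner is one as well.

\subsection{Unitarity}

\begin{thm}\label{thm:unitary}
Let $\mu=t_j\la$. There is a vertex operator $\Phi=\Phi^j$ for $V_j$, unique up to a phase, which extends to a unitary operator
\begin{align*}
\Phi:\Vb(\la)\overset{\sim}{\longrightarrow}\Vb(\mu)\otimes V_j.
\end{align*}
For $x\in V(\la)$, the function $\Phi(z)x$ is holomorphic in $0<|z|<q^{-h-1}$ with values in $\Vb(\mu)\otimes V_j$.
\end{thm}
\begin{proof}
Let $\Phi\ne0$ be a vertex operator. By Proposition \ref{prop:conv}, $\Phi(z)u_\la$ has finite norm for $0<|z|<q^{-h-1}$. By Lemma \ref{lem:bounded}, applied to $W=V_j(z)$, so does $\Phi(z)x$ for every $x\in V(\la)$. The homogeneous components of $\Phi x$ are orthogonal, so $\Phi(z)x$ is holomorphic. The pull-back of the inner product by $\Phi$ is an invariant form on $V(\la)$. Hence we can normalize $\Phi$ to be an isometry.

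It remains to prove $\Phi\Phi^\dagger=1$. Let $\Phi':\Vb(\mu)\to\Vb(t_j\mu)\otimes V_j$ be the next isometric vertex operator. For $|z|=1$ consider the two bounded intertwiners
\begin{align*}
B_1(z)=\Phi(z)\Phi^\dagger,\qquad
B_2(z)=(\Phi'^{\dagger}\otimes1)\,(1\otimes\Rc_{j,j}(z))\,(\Phi'(z)\otimes1)
\end{align*}
from $\Vb(\mu)\otimes V_j$ to $\Vb(\mu)\otimes V_j(z)$. The first has norm $1$, and the second has norm at most $1$. The module $V_j\otimes V_j(z)^\vee$ is simple for all but finitely many $z$. For such $z$, Corollary \ref{cor:unique} gives $B_2(z)=c(z)B_1(z)$ with $|c(z)|\le1$.

As $z\to1$ we have $B_1(z)\to\Phi\Phi^\dagger$ and $B_2(z)\to1$ strongly. So the identity is a multiple of the projection $\Phi\Phi^\dagger$, and $\Phi\Phi^\dagger=1$.
\end{proof}

From now on $\{v_a\}$ is an orthonormal basis of weight vectors. Unitarity reads
\begin{align}\label{cuntz}
\sum_a\Phi_a^\dagger\Phi_a=1,\qquad\Phi_a\Phi_b^\dagger=\delta_{a,b}.
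\end{align}
Iterating $\Phi$, we get a unitary vertex operator
\begin{align}\label{Phin}
\Phi^{(n)}=(\Phi\otimes1^{\otimes(n-1)})\cdots(\Phi\otimes1)\Phi:\ \Vb(\la)\to\Vb(t_j^n\la)\otimes V_j^{\otimes n}.
\end{align}

\subsection{Crossing symmetry}
The dimensions of the graded pieces of $V(\la)$ grow subexponentially. So
\begin{align*}
\Omega_\la=q^{\sD}\big/\bigl(\Tr_{V(\la)}q^{2\sD}\bigr)^{1/2}
\end{align*}
is a Hilbert--Schmidt operator of norm one on $\Vb(\la)$. Each $\Phi_a$ shifts classical weights by a fixed amount. Hence there are constants $\kappa_a>0$ such that, for real $s$ and as formal operators,
\begin{align}\label{kappa}
\Omega_\mu^{-s}\Phi_a\Omega_\la^{s}=\kappa_a^s\,\Phi_a(q^{-hs}).
\end{align}

\begin{prop}\label{prop:cross}
The operators $\Pt_a=\Omega_\la\Phi_a^\dagger\Omega_\mu^{-1}$ are the components, in the dual basis, of a unitary vertex operator $\Pt:\Vb(\mu)\to\Vb(\la)\otimes V_j^\sharp$. We have
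\begin{align}\label{cross}
\Pt_a(z)=\kappa_a\,\Phi_a(q^{-h}/\bar z)^\dagger.
\end{align}
The operators $\Phi_a(z)$ and $\Pt_a(z)$ are bounded for $z$ in the annulus
\begin{align*}
\An=\{z\mid1\le|z|\le q^{-h}\}.
\end{align*}
\end{prop}
\begin{proof}
Since $\Phi^\dagger$ is an intertwiner, the $\Phi_a^\dagger$ are the components of a vertex operator for $V_j^*$. On a level one module we have $\theta(y)=q^{-\sD}yq^{\sD}$. Therefore the $q^{\sD}\Phi_a^\dagger q^{-\sD}$ are the components of a vertex operator for $V_j^\sharp$.

The module $V_j^\sharp$ is unitary and fundamental. By Lemma \ref{lem:unitary} it has the form $V_{j^*}(c)$ with $|c|=1$. By Corollary \ref{cor:unique} and Theorem \ref{thm:unitary}, $\Pt$ is a multiple of a unitary operator, say $\sum_a\Pt_a^\dagger\Pt_a=\gamma$. Then $\sum_a\Phi_a\Omega_\la^2\Phi_a^\dagger=\gamma\,\Omega_\mu^2$, and taking traces gives $\gamma=1$.

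Formula \eqref{cross} follows from \eqref{kappa}. It shows that $\Phi_a(z)$ is bounded on both boundary circles of $\An$. Its matrix elements between algebraic vectors are Laurent polynomials, so it is bounded on $\An$ by the maximum principle. By \eqref{cross}, the same holds for $\Pt_a(z)$.
\end{proof}

\section{Transfer matrices}\label{sec:T}

\subsection{Definition and analytic properties}
Let $\cH_\la$ be the Hilbert space of Hilbert--Schmidt operators on $\Vb(\la)$, that is, the completion of $V(\la)\otimes V(\la)^*$. Set $\cH=\bigoplus_{\la\in\Lambda}\cH_\la$. The operators $|x\rangle\langle x'|$ with $x,x'\in V(\la)$ span a dense subspace $\cH^{alg}$.

For $j\in I$ and $z\in\An$, define the transfer matrix $T_j(z):\cH_\la\to\cH_{t_j\la}$ by
\begin{align}\label{T}
T_j(z)X=\sum_a\Phi_a(z)\,X\,\Pt_a(z),\qquad \Phi=\Phi^j.
\end{align}
For $|z|=1$ we also consider the $*$-homomorphism
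\begin{align*}
\sigma_{j,z}(B)=\Phi(z)^\dagger(B\otimes1)\Phi(z)
\end{align*}
from bounded operators on $\Vb(t_j\la)$ to bounded operators on $\Vb(\la)$.

\begin{prop}\label{prop:T}
\begin{enumerate}
\item[(i)] For $|z|=1$ the operators $T_j(z)$ are unitary and commute with each other. They satisfy
\begin{align}\label{cov}
T_j(z)^{-1}(BX)=\sigma_{j,z}(B)\,T_j(z)^{-1}X.
\end{align}
\item[(ii)] For $z\in\An$ we have $\|T_j(z)\|\le1$ and $T_j(z)\Omega_\la=\Omega_{t_j\la}$.
\item[(iii)] For $X\in\cH^{alg}$, the vector $T_j(z)X$ extends holomorphically to the larger annulus $\An^+=\{z\mid q<|z|<q^{-h-1}\}$.
\end{enumerate}
\end{prop}
\begin{proof}
By \eqref{cross}, $T_j(z)$ sends $|x\rangle\langle x'|$ to
\begin{align*}
\sum_a\kappa_a\,|\Phi_a(z)x\rangle\langle\Phi_a(q^{-h}/\bar z)x'|.
\end{align*}
So (iii) follows from Theorem \ref{thm:unitary}.

For $|\zeta|=1$, the unitary map $X\mapsto\zeta^DX\zeta^{-D}$ fixes $\Omega_\la$ and conjugates $T_j(z)$ to $T_j(\zeta z)$. The adjoint of $T_j(1)$ is $X\mapsto\sum_a\Phi_a^\dagger X\Pt_a^\dagger$. The relations \eqref{cuntz} for $\Phi$ and for $\Pt$ show that $T_j(1)$ is unitary and give \eqref{cov}. They also give, with $\mu=t_j\la$,
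\begin{align*}
T_j(1)\Omega_\la=\sum_a\Phi_a\Omega_\la\Pt_a=\Omega_\mu\sum_a\Pt_a^\dagger\Pt_a=\Omega_\mu.
\end{align*}
By \eqref{cross}, $T_j(q^{-h})X=(T_j(1)X^\dagger)^\dagger$. Hence $T_j(z)$ is isometric on both boundary circles of $\An$, and $\|T_j(z)\|\le1$ by the maximum principle. It follows that $T_j(z)X$ is continuous on $\An$ and holomorphic inside, for every $X\in\cH$. Since $T_j(z)\Omega_\la$ is constant on the unit circle, it is constant on $\An$. This proves (ii).

Let $|z|=|w|=1$. By (F1) and Corollary \ref{cor:unique}, the unitary vertex operators
\begin{align*}
(\Phi^j(w)\otimes1)\,\Phi^i(z)\qquad\text{and}\qquad(1\otimes\Rc_{i,j}(z/w))\,(\Phi^i(z)\otimes1)\,\Phi^j(w)
\end{align*}
differ by a phase. As $\Rc_{i,j}(z/w)$ is unitary, we get $\sigma_{i,z}\sigma_{j,w}=\sigma_{j,w}\sigma_{i,z}$. The vectors $B\Omega_\la$ are dense in $\cH_\la$. So $T_i(z)$ and $T_j(w)$ commute, by \eqref{cov} and (ii).
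\end{proof}

\subsection{Functional relations}

\begin{prop}\label{prop:TT}
For $q^{-1}\le|z|\le q^{1-h}$ we have
\begin{align}\label{TT}
T_i(qz)\,T_i(q^{-1}z)=\prod_{j\sim i}T_j(z).
\end{align}
\end{prop}
\begin{proof}
A pair of bounded vertex operators $\Phi^W$ for $W$ and $\Pt^W$ for $W^\sharp$ defines a map $X\mapsto\sum_a\Phi^W_aX\Pt^W_a$, where components are taken in dual bases. By Lemma \ref{lem:bounded}, a product of transfer matrices has this form, with $W$ the corresponding tensor product.

All spectral parameters in \eqref{TT} lie in $\An$. The left hand side corresponds to $W=V_i(qz)\otimes V_i(q^{-1}z)$, and the right hand side to $N=\bigotimes_{j\sim i}V_j(z)$. By (F2) and Lemma \ref{lem:KR}, $\Phi^W$ takes values in the submodule $N\subset W$. So only the image of $\Pt^W$ under $W^\sharp\to N^\sharp$ contributes, and the left hand side also comes from a pair of vertex operators for $N$ and $N^\sharp$.

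These modules are simple by (F1). By Corollary \ref{cor:unique}, the two sides of \eqref{TT} are proportional on each $\cH_\la$. They agree and are non-zero on $\Omega_\la$, so they are equal.
\end{proof}

\section{Bethe ansatz}\label{sec:bethe}

\subsection{The joint spectrum}
The unitary operators $T_j(z)$, $|z|=1$, generate an abelian von Neumann algebra. We diagonalize it, writing $\cH=\int^\oplus\cH_\chi\,d\chi$. Statements about $\chi$ are meant for almost every $\chi$.

\begin{lem}\label{lem:hol}
There are holomorphic functions $\tau_j(z)=\tau_j(z;\chi)$ on $\An^+$ such that, for $z\in\An$, the operator $T_j(z)$ acts on $\cH_\chi$ as the scalar $\tau_j(z;\chi)$. We have $|\tau_j|=1$ on the unit circle and $|\tau_j|\le1$ on $\An$.
\end{lem}
\begin{proof}
The Fourier coefficients $T_{j,n}$ of $T_j(z)$ on the unit circle lie in the von Neumann algebra. So they act by functions $\tau_{j,n}(\chi)$. Let $X\in\cH^{alg}$ and $q<r<q^{-h-1}$. By Proposition \ref{prop:T}(iii), $\sum_nr^n\|T_{j,n}X\|<\infty$. Hence $\sum_nr^n|\tau_{j,n}(\chi)|<\infty$ for almost every $\chi$ with $X(\chi)\ne0$.

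Let $X$ run over a countable dense set and $r$ over rational numbers. We find that $\tau_j(z)=\sum_n\tau_{j,n}z^n$ converges on $\An^+$. For $z\in\An$ the operator $T_j(z)$ is multiplication by $\tau_j(z)$ on $\cH^{alg}$, hence everywhere. The bounds on $|\tau_j|$ hold on countable dense sets of $z$ by Proposition \ref{prop:T}, and extend by continuity.
\end{proof}

\begin{thm}\label{thm:spec}
For almost every $\chi$ there is a finite collection $(j_1,\xi_1),\dots,(j_n,\xi_n)$, with $n\ge0$, $j_a\in I$, $|\xi_a|=1$ and
\begin{align}\label{neutral}
\varpi_{j_1}+\dots+\varpi_{j_n}\in Q,
\end{align}
such that for all $i\in I$ and $q<|z|<q^{-1}$
\begin{align}\label{tau}
\tau_i(z)=c_i\,z^{-w_i}\exp\Bigl(-\sum_{a=1}^n\sum_{r\ne0}\Ct_{i,j_a}(q^{|r|})\,\frac{(z/\xi_a)^r}{r}\Bigr).
\end{align}
Here $w_i=\sum_a(C^{-1})_{i,j_a}$, and the constants satisfy $c_i^2\prod_{j\sim i}c_j^{-1}=\prod_{a:\,j_a=i}(-\xi_a)$.
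\end{thm}
\begin{proof}
Since $|\tau_i|=1$ on the unit circle, we have $\tau_i(z)\overline{\tau_i(1/\bar z)}=1$ for $q<|z|<q^{-1}$. So $\tau_i$ has no zeroes in this annulus, and there
\begin{align*}
\tau_i(z)=c_i\,z^{-w_i}\exp\Bigl(-\sum_{r\ne0}b_{i,r}\frac{z^r}r\Bigr),\qquad w_i\in\Z.
\end{align*}
The same reflection formula extends $\tau_i$ meromorphically to $q^{h+1}<|z|<q^{-h-1}$. By Proposition \ref{prop:TT}, the relation
\begin{align}\label{tautau}
\tau_i(qz)\,\tau_i(q^{-1}z)=\prod_{j\sim i}\tau_j(z)
\end{align}
holds on the circle $|z|=q^{-h/2}$. By analytic continuation it holds on the unit circle.

The circle $|z|=q^{-1}$ lies inside $\An^+$, so $\tau_i$ has a finite number $N_i$ of zeroes on it, counted with multiplicity. Write them as $\xi/q$, and let the pairs $(i,\xi)$, for all $i$, be the collection in the statement. Put $p_{i,r}=\sum_\xi\xi^{-r}$, with the sum over the zeroes of $\tau_i$, and
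\begin{align*}
\phi_\xi(z)=\frac{1-qz/\xi}{1-q\xi/z},\qquad g_i(z)=\frac{\tau_i(z)}{\prod_\xi\phi_\xi(z)}.
\end{align*}
By reflection, $g_i$ is holomorphic and non-zero near the closed annulus $q\le|z|\le q^{-1}$. On this closed annulus
\begin{align*}
g_i(z)=c_i\,z^{-w_i}\exp\Bigl(-\sum_{r\ne0}\bigl(b_{i,r}-q^{|r|}p_{i,r}\bigr)\frac{z^r}r\Bigr).
\end{align*}
Moreover,
\begin{align*}
\phi_\xi(qz)\,\phi_\xi(q^{-1}z)=-\frac z\xi\cdot\frac{1-q^2z/\xi}{1-q^2\xi/z}.
\end{align*}

Substitute these expressions into \eqref{tautau} for $|z|=1$. The winding numbers give $2w_i-\sum_{j\sim i}w_j=N_i$. This is the formula for $w_i$, and $w_i\in\Z$ gives \eqref{neutral}. The constant factors give the condition on the $c_i$. The Fourier coefficients of the logarithms give
\begin{align*}
(q^r+q^{-r})\bigl(b_{i,r}-q^{|r|}p_{i,r}\bigr)+q^{2|r|}p_{i,r}=\sum_{j\sim i}b_{j,r}.
\end{align*}
That is, $(q^r+q^{-r})b_{i,r}-\sum_{j\sim i}b_{j,r}=p_{i,r}$. Hence $b_{i,r}=\sum_j\Ct_{i,j}(q^{|r|})\,p_{j,r}$, which is \eqref{tau}.
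\end{proof}

We call the pairs $(j_a,\xi_a)$ {\it particles}. Let $E_i$ be the self-adjoint operator of multiplication by $-\tau_i'(1)/\tau_i(1)$. By \eqref{tau} and \eqref{mass},
\begin{align}\label{E}
E_i(\chi)=\sum_{a=1}^n\ve_{i,j_a}(\xi_a)\ \ge\ \sum_{a=1}^nm_{i,j_a}.
\end{align}

\subsection{The vacuum}

\begin{prop}\label{prop:vac}
The subspace of $\cH$ with no particles is spanned by the $\Omega_\la$, $\la\in\Lambda$.
\end{prop}
\begin{proof}
There are no particles exactly when all $\tau_j$ are constant. So the $\Omega_\la$ lie in this subspace, by Proposition \ref{prop:T}(ii). Let $L=\det C=|P/Q|$. In the absence of particles $c_j^L=1$ for all $j$, and $T_j(z)^L$ preserves each $\cH_\la$. It therefore suffices to show that a vector $X\in\cH_\la$ with
\begin{align*}
T_j(z)^LX=X\qquad(j\in I,\ |z|=1)
\end{align*}
is a multiple of $\Omega_\la$.

The space of such $X$ is stable under conjugation by $\zeta^{\sD}$, $|\zeta|=1$, since this conjugation takes $T_j(z)$ to $T_j(\zeta^hz)$. So we may assume that $X$ is homogeneous for $\sD$. Then $B=X\Omega_\la^{-1}$ is a homogeneous operator on $V(\la)$.

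Fix $j$, and let $n$ be a multiple of $L$. Denote by $\Phi_{\mathbf a}$, $\Pt_{\mathbf a}$ the products of $n$ components which occur in $T_j(1)^n$. Multiply the equation $T_j(z)^nX=X$ on the right by $\Pt_{\mathbf a}(z)^\dagger$ and use \eqref{cuntz} for $\Pt$. We get
\begin{align*}
\Phi_{\mathbf a}(z)X=X\,\Pt_{\mathbf a}(z)^\dagger=X\,\Omega_\la^{-1}\Phi_{\mathbf a}(z)\Omega_\la.
\end{align*}
Thus $B$ commutes with all homogeneous components $\Phi_{\mathbf a,m}$ of $\Phi_{\mathbf a}$. The same argument for $V_j^\sharp\simeq V_{j^*}(c)$ shows that $B$ commutes with the components of $\Pt_{\mathbf a}$. These are non-zero multiples of the $\Phi_{\mathbf a,m}^\dagger$. So both $B$ and $B^\dagger$ commute with all $\Phi_{\mathbf a,m}^\dagger$.

We claim that the vectors $\Phi_{\mathbf a,m}^\dagger u_\la$ span $V(\la)$ as $n,\mathbf a,m$ vary. They are the homogeneous components of the vectors $\psi(w)$ attached to the map $\Psi=\Phi^{(n)\dagger}$ and the simple module $W=V_j^{\otimes n}$. Their span is stable under $U^+$ by \eqref{psi}. By Lemma \ref{lem:unique}, it contains the extremal vector of classical weight $\la+n\varpi_j$. The claim follows from (L3).

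One of $B$, $B^\dagger$ has principal degree at most zero, and so sends $u_\la$ to a multiple of $u_\la$. By the claim this operator is a scalar. Hence $X\in\C\,\Omega_\la$.
\end{proof}

\begin{prop}\label{prop:mix}
There is a constant $0<\varkappa<1$, depending only on $q$ and $h$, with the following property. Let $\sigma=\sigma_{i,1}$ and $\mu=t_i^n\la$. For every bounded operator $B$ on $\Vb(\mu)$,
\begin{align}\label{mix}
\Bigl\|\Omega_\la^{1/2}\bigl(\sigma^n(B)-\Tr(\Omega_\mu^2B)\bigr)\Omega_\la^{1/2}\Bigr\|_{\cH}\le\varkappa^n\|B\|.
\end{align}
\end{prop}
\begin{proof}
Put $z_0=q^{-h/2}$. If there is at least one particle, then $w_i$ is a positive integer. By \eqref{tau}, the mean of $\log|\tau_i|$ over the circle $|z|=q^{-1/2}$ is $w_i\log q^{1/2}$. So $|\tau_i|\le q^{1/2}$ somewhere on this circle. Since $\tau_i$ maps the interior of $\An$ to the unit disc, the Schwarz--Pick lemma gives $|\tau_i(z_0)|\le\varkappa<1$ with $\varkappa=\varkappa(q,h)$. By Proposition \ref{prop:vac}, the normal operator $T_i(z_0)$ has norm at most $\varkappa$ on the orthogonal complement of the vectors $\Omega_\la$, and it permutes these vectors.

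By \eqref{kappa} and \eqref{cross}, $T_i(z_0)X=\sum_aG_aXG_a^\dagger$ with $G_a=\Omega_{t_i\la}^{-1/2}\Phi_a\Omega_\la^{1/2}$. Therefore
\begin{align*}
\bigl(T_i(z_0)^\dagger\bigr)^n\bigl(\Omega_\mu^{1/2}B\,\Omega_\mu^{1/2}\bigr)=\Omega_\la^{1/2}\sigma^n(B)\,\Omega_\la^{1/2}.
\end{align*}
The vector $\Omega_\mu^{1/2}B\Omega_\mu^{1/2}$ has norm at most $\|B\|$, by H\"older's inequality. Its component along $\Omega_\mu$ is $\Tr(\Omega_\mu^2B)\,\Omega_\mu$. This gives \eqref{mix}.
\end{proof}

\section{Ground states}\label{sec:gs}

We return to the chain of Section \ref{sec:chain}. Write $\Phi=\Phi^i$, $\sigma_z=\sigma_{i,z}$, $\sigma=\sigma_1$ and $T(z)=T_i(z)$.

\subsection{The action of observables}
View $b\in\End V_i^{\otimes n}$ as an observable on the sites $-n+1,\dots,0$. Let $\pi(b)$ act on $\cH_\la$ as left multiplication by
\begin{align*}
\Phi^{(n)\dagger}(1\otimes b)\,\Phi^{(n)}.
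\end{align*}
By \eqref{Phin}, this is a representation of the observables on the sites $\le0$, and $\sigma$ shifts them one site to the left. By \eqref{cov}, conjugation by $T(1)^{-1}$ does the same. So $\pi$ extends uniquely to a representation of $\mathfrak A$ on $\cH$ in which $T(1)$ implements the shift to the right. It preserves each $\cH_\la$.

Define the state $\omega_\la(b)=\langle\Omega_\la,\pi(b)\Omega_\la\rangle$. The shift permutes these states, since $T(1)\Omega_\la=\Omega_{t_i\la}$. For matrix units on the sites $-n+1,\dots,0$ we have
\begin{align}\label{trace}
\omega_\la\bigl(\mathsf e_{a_1,b_1}\otimes\dots\otimes\mathsf e_{a_n,b_n}\bigr)
=\frac{\Tr_{V(\la)}\bigl(q^{2\sD}\,\Phi_{a_n}^\dagger\cdots\Phi_{a_1}^\dagger\Phi_{b_1}\cdots\Phi_{b_n}\bigr)}{\Tr_{V(\la)}q^{2\sD}}.
\end{align}
This is the formula proposed in \cite{JMMN}, \cite{JM}.

\begin{lem}\label{lem:H}
For local $b$, the vector $\pi(b)\Omega_\la$ lies in the domain of $E_i$, and
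\begin{align*}
E_i\,\pi(b)\Omega_\la=\pi(\partial b)\Omega_\la.
\end{align*}
\end{lem}
\begin{proof}
Since $E_i$ commutes with $T(1)$, we may assume that $b$ is supported on sites $\le-1$. Then $\pi(b)=\sigma(B)$, where $B=\Phi^{(n)\dagger}(1\otimes b')\Phi^{(n)}$. Enlarging $n$, we may assume that $b'\in\End V_i^{\otimes n}$ acts trivially on the first factor.

For $|z|=1$ consider the unitary vertex operators
\begin{align*}
\Xi_z=(\Phi^{(n)}\otimes1)\,\Phi(z),\qquad\Xi'_z=(\Phi(z)\otimes1^{\otimes n})\,\Phi^{(n)}
\end{align*}
for the simple modules $V_i^{\otimes n}\otimes V_i(z)$ and $V_i(z)\otimes V_i^{\otimes n}$. Let $M(z)$ be the unitary intertwiner from the second module to the first which is the product of $n$ operators $\Rc_{i,i}(z)$. By \eqref{H},
\begin{align*}
M(z)=1-(z-1)\sum_{k=1}^nH_{k,k+1}+O(|z-1|^2),
\end{align*}
where $k$ numbers the $n+1$ tensor factors. By Corollary \ref{cor:unique}, $\Xi_z$ and $(1\otimes M(z))\Xi'_z$ differ by a phase. Hence
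\begin{align*}
\sigma_z(B)=\Xi_z'^{\dagger}\bigl(1\otimes M(z)^{-1}(b'\otimes1)M(z)\bigr)\Xi'_z.
\end{align*}

Expand the middle factor at $z=1$. The constant term $b'\otimes1$ acts trivially on $V_i(z)$, so it contributes $\sigma(B)$ for every $z$. The linear term is $\sum_k[H_{k,k+1},b'\otimes1]$, and the sum contains every bond which meets the support of $b$. Also $\Xi'_z$ and its adjoint are strongly continuous. Therefore, as $z\to1$ along the circle,
\begin{align*}
\frac{T(z)^{-1}-T(1)^{-1}}{z-1}\,B\Omega_{t_i\la}=\frac{\sigma_z(B)-\sigma(B)}{z-1}\,\Omega_\la\longrightarrow\pi(\partial b)\Omega_\la
\end{align*}
in norm. In each fiber $\cH_\chi$ the left hand side converges to $E_i(\chi)$ times the component of $T(1)^{-1}B\Omega_{t_i\la}=\pi(b)\Omega_\la$. The two limits agree almost everywhere.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $\g$ be of untwisted type $ADE$, let $0<q<1$, and consider the chain \eqref{H} with sites $V_i$. For every level one weight $\la\in\Lambda$ the following hold.
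\begin{enumerate}
\item[(i)] The state $\omega_\la$ given by \eqref{trace} is a pure ground state.
\item[(ii)] Its GNS space is $\cH_\la$. The observables on the sites $\le0$ generate all left multiplications by bounded operators on $\Vb(\la)$, and the density matrix of this half-line is $q^{2\sD}/\Tr q^{2\sD}$.
\item[(iii)] The Hamiltonian is the restriction of $E_i$ to $\cH_\la$. Its kernel is $\C\,\Omega_\la$. Every non-zero point of its spectrum has the form
\begin{align*}
\ve_{i,j_1}(\xi_1)+\dots+\ve_{i,j_n}(\xi_n),\qquad n\ge1,\quad|\xi_a|=1,\quad\varpi_{j_1}+\dots+\varpi_{j_n}\in Q.
\end{align*}
In particular there is a spectral gap. It is at least the minimum of $\sum_am_{i,j_a}$ over all such $j_1,\dots,j_n$.
\item[(iv)] If $b$ is supported on the sites $\le-n$ and $b'$ on the sites $\ge1$, then
\begin{align*}
|\omega_\la(bb')-\omega_\la(b)\,\omega_\la(b')|\le\varkappa^n\,\|b\|\,\|b'\|.
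\end{align*}
\end{enumerate}
\end{thm}
\begin{proof}
We start with (ii). Suppose that a bounded operator $B$ on $\Vb(\la)$ commutes with all observables on the sites $\le0$. Since $\Phi^{(n)}$ is unitary, for each $n$ we have $B=\sigma^n(B_n)$ with $\|B_n\|=\|B\|$. Letting $n\to\infty$ in \eqref{mix}, we see that $\Omega_\la^{1/2}B\Omega_\la^{1/2}$ is a multiple of $\Omega_\la$. So $B$ is a scalar. By the bicommutant theorem these observables generate all bounded operators on $\Vb(\la)$. Since $\Omega_\la$ has dense range and is injective, it is a cyclic vector in $\cH_\la$. This proves (ii).

By Lemma \ref{lem:H} and \eqref{E},
\begin{align*}
\omega_\la(b^*\partial b)=\langle\pi(b)\Omega_\la,E_i\,\pi(b)\Omega_\la\rangle\ge0,
\end{align*}
so $\omega_\la$ is a ground state. The vectors $\pi(b)\Omega_\la$ with $b$ local are dense in $\cH_\la$, and they are analytic for both $E_i$ and the Hamiltonian. The two operators agree on these vectors, hence coincide on $\cH_\la$. Now (iii) follows from \eqref{E}, Theorem \ref{thm:spec} and Proposition \ref{prop:vac}. Note that the set of sums in (iii) is closed, by \eqref{mass}.

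The commutant of $\pi(\mathfrak A)$ on $\cH_\la$ commutes with the time evolution \cite[Proposition 5.3.19]{BR}. So it preserves the line $\C\,\Omega_\la$. As $\Omega_\la$ is cyclic, the commutant consists of scalars. This completes (i).

In (iv), $\pi(b)$ is left multiplication by $\sigma^n(B)$ with $\|B\|\le\|b\|$. By (ii), $\pi(b')$ commutes with all left multiplications. So it is right multiplication by some $B'$ with $\|B'\|\le\|b'\|$. Then
\begin{align*}
\omega_\la(bb')=\Tr\bigl(\Omega_\la^{1/2}\sigma^n(B)\Omega_\la^{1/2}\cdot\Omega_\la^{1/2}B'\Omega_\la^{1/2}\bigr),
\end{align*}
and (iv) follows from \eqref{mix} and the Cauchy--Schwarz inequality.
\end{proof}

{\it Example.} For $\slth$ we have $\ve(e^{\sqrt{-1}\,\vartheta})=\frac K\pi\operatorname{dn}\bigl(\frac{K\vartheta}\pi\bigr)$, where $K$ and $k'$ are the complete elliptic integral and the complementary modulus for the nome $q$. Condition \eqref{neutral} says that $n$ is even. Thus the spectrum of \eqref{XXZ} above each $\omega_\la$ consists of energies of an even number of spinons. The gap is at least $4(q^{-1}-q)Kk'/\pi$, which is the two-spinon threshold given by the Bethe ansatz \cite{dCG}, \cite{JM}.

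\appendix
\section{Convergence of vertex operators}

We prove the estimate used in Theorem \ref{thm:unitary}. The argument is the derivation of the $q$-difference equation of Frenkel and Reshetikhin \cite{FR}, adapted to the inner product. Put $\mathsf p=q^{2h+2}$ and $V=V_j$.

\begin{prop}\label{prop:conv}
Let $\Phi:V(\la)\to\Vh(\mu)\otimes V$ be a vertex operator, and let $w_d$ be the component of $w=\Phi u_\la$ of degree $d$. Then $\|w_d\|^2=O((s\mathsf p)^d)$ for every $s>1$.
\end{prop}
\begin{proof}
Write $\cR=\sum a\otimes b$. Drinfeld's element $\sum b\,S^2(a)$ acts on the highest weight module $V(\mu)$ as $q^{2\rho-(\mu,\mu+2\rho)}$, see \cite{Dr}. In terms of \eqref{Theta}, this says that on the subspace of affine weight $\nu$
\begin{align}\label{cas}
\sum_\beta q^{-(\nu+2\rho,\beta)}\sum_lF_{\beta,l}E_{\beta,l}=q^{(\nu,\nu+2\rho)-(\mu,\mu+2\rho)}.
\end{align}
Let $\eta$ be a weight of $V$. The part of $w_d$ with second factor in $V_\eta$ has first factor of degree $d$ and classical weight $\la-\eta$. For this $\nu$, the right hand side of \eqref{cas} equals $\mathsf p^{-d}\gamma_\eta$, where $\gamma_\eta>0$ does not depend on $d$. Here we used $(\mu+\rho,\delta)=1+h$.

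The equations $\Delta(e_i)w=0$ and $\Delta(k_i)w=q^{(\la,\al_i)}w$ give
\begin{align*}
(E\otimes1)w=q^{(\la,\beta)}\bigl(1\otimes S^{-1}(E)\bigr)w,\qquad
(F^*\otimes1)w=\bigl(1\otimes S(F)^*\bigr)w
\end{align*}
for $E\in U^+_\beta$ and $F\in U^-_{-\beta}$. Indeed, this is immediate for $e_i$ and $f_i$, and it passes to products. Let $n(\beta)$ be the coefficient of $\al_0$ in $\beta$. For weight-preserving $Y\in\End V$ set $g_d(Y)=\langle w_d,(1\otimes Y)w_d\rangle$. Since $V(\mu)$ and $V$ are unitary,
\begin{align*}
\langle w_d,(FE\otimes Y)w_d\rangle=q^{(\la,\beta)}\,g_{d-n(\beta)}\bigl(S(F)\,Y\,S^{-1}(E)\bigr).
\end{align*}

Take $Y\in\End V_\eta$ and apply \eqref{cas} in the first factor. Using $(\la-\nu,\beta)=(\eta,\beta)$ and $q^{-2(\rho,\beta)}S^{-1}(E)=S(E)$, we obtain
\begin{align}\label{rec}
\mathsf p^{-d}\gamma_\eta\,g_d(Y)=\sum_\beta q^{(\eta,\beta)}\,g_{d-n(\beta)}\Bigl(\sum_lS(F_{\beta,l})\,Y\,S(E_{\beta,l})\Bigr).
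\end{align}
From $(S\otimes S)\cR=\cR$ we get $(S\otimes S)\Theta=q^{t_\infty}\cR$. Hence the matrix entries of $\sum_lS(E_{\beta,l})\otimes S(F_{\beta,l})$ on $V\otimes V$ are entries of the coefficient of $z^{n(\beta)}$ in $q^{t_\infty}\cR$ on $V(z)\otimes V$. By (F3) they are $O(s^{n(\beta)})$. For a given $n(\beta)$ only a bounded number of $\beta$ contribute to \eqref{rec}, and the factors $q^{(\eta,\beta)}$ are bounded. So there is a constant $c$ with
\begin{align*}
\|g_d\|\le c\,\mathsf p^d\sum_{n=0}^ds^n\|g_{d-n}\|.
\end{align*}

Put $x_d=\|g_d\|(s\mathsf p)^{-d}$. Then $x_d\le c\sum_{m\le d}\mathsf p^mx_m$. For large $d$ this gives $x_d\le2c\sum_{m<d}\mathsf p^mx_m$. Since $\sum_m\mathsf p^m<\infty$, the sequence $x_d$ is bounded. Finally, $\|w_d\|^2=g_d(1)$.
\end{proof}

\end{document}
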